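\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Oscillatory integrals with arbitrary smooth phases]
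{Endpoint estimates and leading terms of oscillatory integrals
with arbitrary $C^\infty$ phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an oscillatory integral with an arbitrary nonflat
$C^\infty$ phase, in any number of variables, is
$O(t^{-c}(\log t)^{m-1})$. Here $c$ and $m$ are the log canonical
threshold and the multiplicity of an ideal formed from the Taylor series
of the phase. The bound is uniform under perturbations that are small in
some $C^N$ norm. In particular, Varchenko's estimate holds, with the
exact powers of $t$ and $\log t$, for every smooth phase that is
nondegenerate over $\C$ and has Newton distance greater than one.
If the principal face is compact, his leading term is also valid,
whatever the flat terms of the phase may be. We obtain the corresponding
bounds for sublevel sets and local zeta functions.
\end{abstract}

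\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the decay, as $t\to+\infty$, of
\begin{equation}
I_f(t;\varphi)=\int_{\R^n}e^{itf(x)}\varphi(x)\,dx .
\end{equation}
The phase $f$ is a real $C^\infty$ function with a critical point at the
origin, and the amplitude $\varphi$ is a $C^\infty$ function supported
near that point.

For a real analytic phase, resolution of singularities gives an
asymptotic expansion of $I_f$ (see \cite{agv}). Varchenko \cite{var}
showed that, under a nondegeneracy condition, its leading term is
governed by the Newton polyhedron. If the Newton distance $d(f)$ exceeds
one, the integral is of the order $t^{-1/d(f)}(\log t)^{m(f)-1}$, where
$m(f)$ is the Newton multiplicity.

Much less is known for smooth phases. In two variables there are sharp
results of Greenblatt \cite{gre} and Ikromov and M\"uller \cite{im}, and
a substitute for resolution due to Kamimoto \cite{kam}. In arbitrary
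dimension, Kamimoto and Nose \cite{kn} extended Varchenko's theorem to
the class $\hat{\mathcal E}(U)$. It consists of the finite sums
$\sum x^p\psi_p(x)$ with $\psi_p$ smooth and $p$ in the Newton polyhedron
of the sum. Every nonflat smooth function differs from a member of this
class by a flat function, and the effect of that flat function was left
open.

A flat term is negligible at the origin, but at nearby critical points it
acts as an arbitrary small perturbation. The question is therefore tied
to Arnold's problem of estimates that are uniform in the phase. Such
estimates were proved by Duistermaat \cite{dui} for simple singularities
and by Karpushkin \cite{kar} for analytic phases and perturbations in two
variables; see also \cite{gre2}. In three variables the real oscillation
index is already unstable \cite{var}. For holomorphic functions, the
integrals of $|f|^{-2c'}$ are stable when $c'$ is strictly below the log
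canonical threshold (Phong and Sturm \cite{ps}, Demailly and Koll\'ar
\cite{dk}).

We remove the restriction on the class of the phase. Let $c$ and $m$ be
the log canonical threshold and the multiplicity of the ideal of
$\C[[x]]$ generated by the Taylor series of $f$ and of the products
$\partial_if\,\partial_jf$. For every nonflat smooth $f$ we prove
\begin{equation}\label{main}
|I_g(t;\varphi)|\le C\,t^{-c}(\log t)^{m-1}\qquad(t\ge2),
\end{equation}
uniformly for $g$ near $f$ in a suitable $C^N$ norm. When $f$ is
nondegenerate over $\C$ and $d(f)>1$, this gives exactly Varchenko's
bound. We also give a criterion for flat terms to have no influence on
the leading term. It extends the limit formula of \cite{kn} to all smooth
phases of this kind with compact principal face. We know of no earlier
result of this precision for general smooth phases when $n\ge3$.

Let us describe the proof. Replacing the phase by Taylor polynomials on
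cubes of side $t^{-1/N}$ costs a power of $t$, so it cannot give
\eqref{main}. We divide instead, one variable at a time, by high powers
of suitable discriminants. This turns the phase into a tower of
polynomial families whose coefficients are smooth functions of the
remaining variables. We then show that the worst possible choice of these
coefficients may be taken semialgebraic, without losing even a logarithm.
For a semialgebraic choice the estimate is a statement about log
discrepancies. We prove it with the minimal model program. The ascending
chain condition of Hacon, McKernan and Xu controls the power of $t$, and
Koll\'ar's theorem on minimal log canonical centers controls the power of
$\log t$.

Several ideas are borrowed. Eliminating variables by Weierstrass
preparation goes back, in this context, to Phong, Stein and Sturm
\cite{pss}. Oscillation is converted into volume by the stationary set
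method of Basu, Guo, Zhang and Zorin-Kranich \cite{bgzz}. The ideal above
was introduced by Cluckers and Musta\c{t}\u{a} (see \cite{ckm}). The link
between the ascending chain condition and high order perturbations is
that of de Fernex, Ein and Musta\c{t}\u{a} \cite{dfem}.

The plan of the paper is the following. Section~2 defines the invariants
and Section~3 states the results. Sections~4 and~5 contain the
semialgebraic and the birational lemmas. The tower of polynomial families
is built in Section~6 and its volumes are estimated in Section~7.
Section~8 proves the theorems, and Section~9 gives examples.

\medskip
{\it Notation and symbols.}
\begin{enumerate}
\item $x_{\le k}=(x_1,\dots,x_k)$ and $x_{>k}=(x_{k+1},\dots,x_n)$.
\item $\hat f$ is the Taylor series of $f$ at the origin, and $f$ is
{\it flat} if $\hat f=0$.
\item For an ideal $\fa$ with given generators, $|\fa|$ is the sum of
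their absolute values.
\item A {\it Nash} function is an analytic semialgebraic function. We use
the standard facts on semialgebraic sets \cite{bcr}: semialgebraic
choice, curve selection, uniform finiteness and \L ojasiewicz's
inequality.
\end{enumerate}

\section{Newton polyhedra and log canonical thresholds}

\subsection{Newton polyhedra}
Let $\hat f=\sum c_\alpha x^\alpha\ne0$. The Newton polyhedron
$\Gamma_+(f)$ is the convex hull of the sets $\alpha+\R_+^n$ with
$c_\alpha\ne0$. The diagonal meets its boundary at a point
$(d(f),\dots,d(f))$. The smallest face containing this point is the
{\it principal face} $\tau_*$, and $m(f)$ is its codimension. For a
compact face $\gamma$ put $f_\gamma=\sum_{\alpha\in\gamma}c_\alpha x^\alpha$.
We call $f$ {\it nondegenerate over} $\C$ (resp.\ $\R$) if no
$f_\gamma$ has a critical point in $(\C\setminus\{0\})^n$ (resp.\
$(\R\setminus\{0\})^n$).

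\subsection{Thresholds of ideals}
Let $X$ be a smooth variety, or the spectrum of a formal power series
ring, over an algebraically closed field of characteristic zero. For an
ideal $\fa\ne0$ take a log resolution $\pi:Y\to X$ and write
\[
\fa\,\mathcal O_Y=\mathcal O_Y\Bigl(-\sum l_iE_i\Bigr),\qquad
K_{Y/X}=\sum(\nu_i-1)E_i .
\]
Let $c>0$ be rational and $m\ge0$ an integer. We say that $\fa$ is
{\it $(c,m)$-good at} $x\in X$ if, near $\pi^{-1}(x)$, we have
$\nu_i\ge c\,l_i$ for all $i$, and no point lies on more than $m$ of the
$E_i$ with $\nu_i=c\,l_i$. The zero ideal is never good.

This property does not depend on $\pi$. It is open in $x$, passes to
larger ideals, is preserved by regular morphisms, and can be tested on
the completion at $x$. See \cite{jm} for the formal setting. If no point
is mentioned for an ideal of $\C[[x]]$, the closed point is meant. For a
proper nonzero ideal of $\C[[x]]$, the {\it log canonical threshold} is
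the largest $c$ for which it is $(c,n)$-good. Its {\it multiplicity} is
the least $m$ for which it is $(c,m)$-good with that $c$. We put
\[
\fa_f=(\hat f)+(\partial_1\hat f,\dots,\partial_n\hat f)^2\subset\C[[x]].
\]

\begin{lemma}\label{newton}
Let $f$ be nondegenerate over $\C$ with $d(f)>1$. Then $(\hat f)$ and
$\fa_f$ are $(1/d(f),m(f))$-good. If $\tau_*$ is compact, they are
$(1/d(f),m(f)-1)$-good at every nonclosed point.
\end{lemma}

\begin{proof}
It suffices to treat $(\hat f)$. By nondegeneracy, the toric modification
given by a regular subdivision of the fan of $\Gamma_+(f)$ is a log
resolution along the fiber over the closed point, hence everywhere
(\cite{var}, \cite[Section~8]{kn}). The strict transform has $\nu=l=1$.
The toric divisor with primitive vector $a$ has $\nu=\sum a_i$ and
$l=\min\{\langle a,\alpha\rangle:\alpha\in\Gamma_+(f)\}$. So
$\nu\ge l/d(f)$, with equality exactly when the minimum is attained on
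all of $\tau_*$. A cone contains at most $m(f)$ such vectors, and if it
contains $m(f)$ of them, they cut out $\tau_*$. For compact $\tau_*$
their sum then has positive entries, so the corresponding divisors meet
only over the origin.
\end{proof}

\section{Main results}

Let $U$ be an open neighborhood of the origin. In this section
$f:U\to\R$ is smooth and nonflat, with $f(0)=0$ and $\nabla f(0)=0$.

\subsection{Known results}

\begin{theorem}[\cite{var}, \cite{kn}]\label{known}
Let $f\in\hat{\mathcal E}(U)$ be nondegenerate over $\R$, with $d(f)>1$.
If $\varphi$ has sufficiently small support, then
\begin{equation}\label{limit}
\lim_{t\to\infty}t^{1/d(f)}(\log t)^{1-m(f)}I_f(t;\varphi)
\end{equation}
exists. It is nonzero when $\varphi\ge0$ and $\varphi(0)>0$. If $\tau_*$
is compact, it equals $C_f\,\varphi(0)$, where $C_f\ne0$ depends only on
$f_{\tau_*}$.
\end{theorem}

\subsection{Our results}
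Below, $c>0$ is rational and $1\le m\le n$. The best choice is always
the threshold and the multiplicity of the ideal concerned.

\begin{theorem}\label{osc}
Suppose that $\fa_f$ is $(c,m)$-good. Then there are a neighborhood $V$
of the origin, an integer $N$ and constants $\delta,C>0$ such that
\[
|I_g(t;\varphi)|\le C\|\varphi\|_{C^N}\,t^{-c}(\log t)^{m-1}
\qquad(t\ge2)
\]
for all $\varphi\in C_0^\infty(V)$ and all real $g\in C^\infty(U)$ with
$\|g-f\|_{C^N(U)}\le\delta$.
\end{theorem}

\begin{theorem}\label{sub}
Let $F:(U,0)\to(\R^l,0)$ be smooth, and suppose that the ideal generated
by the components of $\hat F$ is $(c,m)$-good. Then there are
$V,N,\delta,C$ such that
\[
\vol\{x\in V:|G(x)|\le\e\}\le C\e^c|\log\e|^{m-1}\qquad(0<\e\le1/2)
\]
for all smooth $G$ with $\|G-F\|_{C^N(U)}\le\delta$. Consequently the
local zeta function $\int_V|G|^s\varphi\,dx$ is holomorphic for
$\operatorname{Re}s>-c$, and is $O((\operatorname{Re}s+c)^{-m})$ for
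$-c<\operatorname{Re}s\le0$, uniformly in $G$.
\end{theorem}

The next theorem says when the leading term is determined by the Taylor
series.

\begin{theorem}\label{flat}
Suppose that $\fa_f$ is $(c,m)$-good, and $(c,m-1)$-good at every
nonclosed point. If $f^\circ$ is real and smooth, $f-f^\circ$ is flat and
$\varphi$ has sufficiently small support, then
\[
I_f(t;\varphi)-I_{f^\circ}(t;\varphi)=o\bigl(t^{-c}(\log t)^{m-1}\bigr).
\]
\end{theorem}

In terms of Newton polyhedra we obtain the following. No assumption is
made on the flat terms of $f$.

\begin{theorem}\label{varch}
Let $f$ be nondegenerate over $\C$, with $d(f)>1$.
\begin{enumerate}
\item The conclusions of Theorem~\ref{osc}, and of Theorem~\ref{sub} with
$F=f$, hold with $c=1/d(f)$ and $m=m(f)$.
\item If $\tau_*$ is compact and $\varphi$ has sufficiently small
support, then the limit \eqref{limit} exists and equals
$C_f\,\varphi(0)$, with the constant $C_f\ne0$ of Theorem~\ref{known}.
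\end{enumerate}
\end{theorem}

\begin{remark}
By Theorem~\ref{known}, neither exponent in (i) can be improved, for any
Taylor series satisfying the hypotheses. Nondegeneracy over $\R$ is not
enough for (i), and (ii) fails for noncompact $\tau_*$ (Section~9).
\end{remark}

\begin{remark}
Theorem~\ref{osc} applies to every nonflat phase, but it is not always
optimal. Its exponent is a complex invariant, and a particular real phase
may decay faster. The exponent can exceed one; for a nondegenerate
critical point $\fa_f=\fm^2$ and we recover $t^{-n/2}$. For $d(f)<1$,
however, it can be smaller than $1/d(f)$. We do not give effective values
of $N$, $\delta$ or $C$.
\end{remark}

\section{Lemmas on semialgebraic families}

\subsection{Three estimates}

\begin{lemma}[\cite{bgzz}]\label{stat}
Let $(P,A)$ run over a semialgebraic family of pairs of bounded real
functions on $[-1,1]^k$, with $|A|\le1$. There is $C$ such that, for all
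$t>0$,
\[
\Bigl|\int e^{itP}A\,dx\Bigr|\le
C\sup_{u\in\R}\vol\{x:A(x)\ne0,\ |P(x)-u|\le\pi/t\}.
\]
\end{lemma}

\begin{proof}
Integrating over the superlevel sets of $\pm A$, we may assume that $A$
is the indicator function of a set $E$. Put
$S(u)=\vol\{x\in E:u\le P\le u+\pi/t\}$. Then
$\int_Ee^{itP}dx=\frac{it}2\int e^{itu}S(u)\,du$, which is bounded by the
total variation of $S$. By \cite{clr}, $S$ is definable in the o-minimal
structure $\R_{\rm an,exp}$ uniformly in all parameters. So it has a
bounded number of intervals of monotonicity.
\end{proof}

\begin{lemma}\label{sard}
Let $G$ run over the real polynomials of bounded degree on a fixed closed
cube. There are a constant $C$ and sets $\mathcal U(G)\subset\R$ with at
most $C$ elements, semialgebraic in $G$, such that
$\operatorname{dist}(G(x),\mathcal U(G))\le C|\nabla G(x)|$ on the cube.
\end{lemma}

\begin{proof}
We follow an argument of D'Acunto and Kurdyka \cite{dak}. For $u$ in the
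range of $G$, choose semialgebraically a point $x(u)$ of $\{G=u\}$ where
$|\nabla G|$ takes its minimum $\gamma(u)$. Let $\mathcal U(G)$ divide
the range into intervals on which $x(u)$ is $C^1$ and $\gamma$ is
monotone. The curves $x(u)$ have bounded length, and
$1\le\gamma(u)|x'(u)|$. Integrate this inequality to $u$ from the
endpoint $u^*$ on the side where $\gamma$ is smaller. This gives
$|u-u^*|\le C\gamma(u)$.
\end{proof}

\begin{lemma}\label{weak}
For a semialgebraic family of sets $E_\alpha\subset[-1,1]^k$ there is a
semialgebraic function $M$ such that
$M(\alpha)\le\vol E_\alpha\le C_\sigma M(\alpha)^{1-\sigma}$ for every
$\sigma\in(0,1)$.
\end{lemma}

\begin{proof}
Use induction on $k$. If $M'(\alpha,x_k)$ serves for the slices, take
$M=\sup_{\lambda>0}\lambda\vol\{x_k:M'>\lambda\}$. The two inequalities
follow from those of Chebyshev and Kolmogorov.
\end{proof}

\subsection{Selections}
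Let $\cS$ be a semialgebraic set of triples $(\e,x,\beta)$, where
$0<\e\le1/2$, $x\in[-1,1]^n$, and $\beta=(\beta_0,\dots,\beta_n)$ has
entries in Euclidean spaces. A {\it selection} is a tuple of Borel
functions $\beta_j=\beta_j(\e,x_{>j})$. It defines the sets
\[
E_\e=\{x:(\e,x,\beta(\e,x))\in\cS\}.
\]
We say that $\cS$ has {\it type} $(c,m)$ if every {\it semialgebraic}
selection satisfies
\begin{equation}\label{type}
\int_s^{2s}\vol E_\e\,\frac{d\e}\e=O(s^c|\log s|^{m-1})\qquad(s\to0).
\end{equation}
The implied constant may depend on the selection.

\begin{proposition}\label{select}
Let $\cS$ have type $(c,m)$, where $c\in\Q_{>0}$ and $1\le m\le n$.
\begin{enumerate}
\item There is $C$ such that $\vol E_\e\le C\e^c|\log\e|^{m-1}$ for all
selections and all $\e$.
\item Suppose also that $\cS\cap\{|x|\ge\rho\}$ has type $(c,m-1)$ for
every $\rho>0$. Then there is $C$ such that, for every small $\tau>0$,
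all $\e\le\e(\tau)$ and all selections,
\[
\vol\bigl(E_\e\cap\{|x|\ge\e^\tau\}\bigr)\le C\tau\,\e^c|\log\e|^{m-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta\ge0$ be a bounded function on $\R$ vanishing outside
$[-1,1]$, and let $R\ge2$. Define $\Lambda_R(\Theta)$ as the supremum of
the $\lambda\ge0$ for which there are $\zeta\in\R$, $r_0>0$ and a sign
with
\[
\Theta(\zeta\pm r)\ge\lambda/r\qquad\text{for all }r\in[r_0,Rr_0].
\]
Clearly
\begin{equation}\label{lam1}
\Lambda_R(\Theta)\log R\le\int\Theta,\qquad
\Lambda_R(\Theta)\le4R^{-1}\sup\Theta .
\end{equation}
Put $\mathcal R=\{2^{2^i}:i\ge0\}$. If $\Theta$ runs over a semialgebraic
family, then
\begin{equation}\label{lam2}
\int\Theta\le C\sum_{R\in\mathcal R}\Lambda_R(\Theta)\log R .
\end{equation}
Indeed, by the preparation theorem \cite{lr}, $[-1,1]$ splits into
boundedly many points and intervals $\zeta\pm(r_1,r_2)$ on which $\Theta$
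is comparable to $a|x-\zeta|^p$, with $p$ in a fixed finite set. If
$r_2\le4r_1$, then $\Theta$ is comparable to a constant there. If
$r_2>4r_1$ and $p\ne-1$, the integral is dominated by a dyadic piece at
one end. In both cases it is $O(\Lambda_2(\Theta))$. In the remaining
case use the largest $R\in\mathcal R$ with $R<r_2/r_1$.

Let $M_0=\sup_{\beta_0}\mathbf 1_{\cS}$, and define inductively
\[
M_j(\e,x_{>j},\beta_{>j};R_1,\dots,R_j)
=\sup_{\beta_j}\Lambda_{R_j}\bigl(x_j\mapsto M_{j-1}\bigr).
\]
These functions are semialgebraic. Put $M(\e;R)=M_n$, where
$R=(R_1,\dots,R_n)$. By \eqref{lam2} and induction on $j$, every
selection satisfies
\begin{equation}\label{upper}
\vol E_\e\le C\sum_{R\in\mathcal R^n}M(\e;R)\prod_i\log R_i .
\end{equation}
By \eqref{lam1}, $M\le4^n/\prod R_i$. Moreover, given a semialgebraic
function $R(\e)$, we can choose $\beta_n,\beta_{n-1},\dots,\beta_0$
semialgebraically so that each supremum is attained up to a factor $2$.
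By \eqref{lam1}, this selection satisfies
\begin{equation}\label{lower}
\vol E_\e\ge2^{-n}M(\e;R(\e))\prod_i\log R_i(\e).
\end{equation}

Let $R_{(j)}$ be the $j$-th largest of the $R_i$, and put $R_{(0)}=1/\e$.
We claim that $\e^{-c}M$ is bounded, and tends to zero uniformly as
$R_{(m)}\to\infty$. Otherwise there is a semialgebraic curve along which
either $\e^{-c}M\to\infty$, or $R_{(m)}\to\infty$ while $\e^{-c}M$ stays
away from zero. Since $M\le4^n/\prod R_i$, we have $\e\to0$ on the curve,
and we use $\e$ as its parameter. Then $M$ and the $R_i$ are asymptotic
to multiples of powers of $\e$. The right side of \eqref{lower} is thus
at least a positive multiple of $\e^c|\log\e|^m$, contradicting
\eqref{type}. This proves the claim, and the argument is also valid for
type $(c,0)$. By semialgebraicity,
\begin{equation}\label{decay}
M(\e;R)\le C\e^cR_{(m)}^{-\sigma}\qquad\text{for some }\sigma>0 .
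\end{equation}

In \eqref{upper}, the terms with some $R_i>\e^{-c-1}$ contribute
$o(\e^c)$. For the others use \eqref{decay} and
$\sum_{R\in\mathcal R,\,R\le T}\log R\le2\log T$. Each of the $m-1$
largest variables contributes $O(|\log\e|)$, and the sum over the rest
converges. This proves (i).

For (ii), let $M^\rho\le M$ be the function attached to
$\cS\cap\{|x|\ge\rho\}$. It is semialgebraic and decreasing in $\rho$.
By the claim, $\sup_{0<\rho\le1}\rho\,\e^{-c}M^\rho$ tends to zero
uniformly as $R_{(m-1)}\to\infty$. Hence, after decreasing $\sigma$,
$M^\rho\le C\e^c\rho^{-1}R_{(m-1)}^{-\sigma}$. Take $\rho=\e^\tau$ with
$2\tau<\sigma$. The terms of \eqref{upper} with
$R_{(m-1)}>\e^{-2\tau/\sigma}$ contribute $o(\e^c)$. If $m=1$ there are
no others. If $m\ge2$, we sum the others by \eqref{decay}, and the
variable $R_{(m-1)}$ now contributes only $O(\tau|\log\e|)$.
\end{proof}

\section{Lemmas on log canonical pairs}

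Varieties in this section are complex, and valuations are nontrivial and
quasi-monomial. The {\it rank} of $v$ is the dimension of the $\Q$-span
of its values. We say that $v$ {\it passes through} a closed point $x$ if
its center contains $x$. Let $A_{X,B}(v)$ be the log discrepancy with
respect to a $\Q$-divisor $B$, which need not be effective. The pair
$(X,B+\fa^c)$ is {\it lc at} $x$ if $A_{X,B}(v)\ge c\,v(\fa)$ for all $v$
through $x$. The valuations giving equality are its {\it lc places}, and
$r_x$ is the largest rank of an lc place through $x$ (zero if there is
none). Thus $\fa$ is $(c,m)$-good at $x$ if and only if $(X,\fa^c)$ is lc
at $x$ and $r_x\le m$.

Fix $n$, a rational number $c>0$ and an integer $q>c$. If
$f_1,\dots,f_q$ are general linear combinations of generators of $\fa$,
we call $D=\frac1q\sum\dv f_l$ a {\it general divisor} of $\fa$. Let
$c'\le c$. By Bertini's theorem on a log resolution, replacing $\fa^{c'}$
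by $c'D$ in a given pair changes neither log canonicity nor the lc places
of an lc pair. We may also require $v(D)=v(\fa)$ for a given $v$.

We use four known theorems.
\begin{enumerate}
\item[(a)] (Dlt modifications \cite[Theorem 10.4]{fuj}.) Let $X$ be normal
and quasi-projective, let $B$ have coefficients in $[0,1]$, and let
$K_X+B$ be $\Q$-Cartier. There is a projective birational $\pi:Y\to X$,
with $Y$ $\Q$-factorial, whose exceptional divisors $E$ satisfy
$A_{X,B}(E)\le0$, and such that $(Y,B_Y)$ is dlt for
$B_Y=\pi_*^{-1}B+\sum E$. If $(X,B)$ is lc, its lc places are the
monomial valuations at the strata of $\lfloor B_Y\rfloor$.
\item[(b)] (\cite[Theorem 4.40]{kol}.) In the lc case of (a), consider the
strata whose image contains $x$. The minimal ones all have the same
dimension.
\item[(c)] (Inversion of adjunction \cite{kaw}.) Let $H$ be a smooth
divisor on a smooth $X$, and let $B$ be effective and not contain $H$. If
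$(H,B|_H)$ is lc at $x$, then so is $(X,H+B)$.
\item[(d)] (Ascending chain condition \cite[Theorem 1.1]{hmx}.) There is a
rational $\eta\in(0,c)$, depending only on $n,c,q$, with the following
property. Suppose that $\dim Y\le n+1$, $E$ is reduced, $D$ is effective
and $\Q$-Cartier, and $qD$ is integral. If $(Y,E+(c-\eta)D)$ is lc, then
so is $(Y,E+cD)$.
\end{enumerate}

\begin{lemma}\label{pure}
Let $(X,B)$ be lc with $B$ effective. Every lc place through $x$ lies in
a closed simplicial cone of dimension $r_x$ of monomial valuations, all
of which are lc places through $x$. In particular it is a limit of such
places of rank $r_x$.
\end{lemma}

\begin{proof}
Its center on a dlt modification contains a minimal stratum as in (b),
and that stratum has codimension $r_x$.
\end{proof}

\begin{lemma}\label{level}
Let $(X,B)$ be lc with $B$ effective, and let $\phi$ be a rational
function whose divisor is supported in $B$. Suppose that $v_0(\phi)<0$
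for some lc place $v_0$ through $x$. Then every lc place $v$ through $x$
with $v(\phi)=0$ has rank less than $r_x$.
\end{lemma}

\begin{proof}
Suppose that $v$ has rank $r=r_x$. On a dlt modification $Y$ it is
monomial in $r$ components $E_1,\dots,E_r$ of $\lfloor B_Y\rfloor$, with
$\Q$-independent weights. No other component of $B_Y$ contains its
center. So $v(\phi)=0$ forces $\ord_{E_i}\phi=0$ for all $i$.

On $X\times\A^1$, with coordinate $z$ on $\A^1$, put
\[
B'=B+\{z=0\}+\delta\dv\bigl(\lambda+(z\phi)^{-1}\bigr),
\]
where $\lambda\in\C$ is general and $\delta>0$ is small and rational.
Then $B'$ is effective. By Bertini's theorem, $(X\times\A^1,B')$ is lc,
and its lc places are the lc places $v'$ of $B+\{z=0\}$ with
$v'(z\phi)\le0$. Perturbing $v_0$ by Lemma~\ref{pure} and giving $z$ a
small positive weight, we find one of rank $r+1$ through $(x,0)$.

The extension of $v$ with $v(z)=0$ is also an lc place of $B'$ through
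$(x,0)$. By Lemma~\ref{pure} it is a limit of such places $v'$ of rank
$r+1$. Eventually $v'(E_i)>0$ for all $i$, so $v'$ is monomial in
$E_1,\dots,E_r,z$ with positive weights. Then $v'(z\phi)=v'(z)>0$, a
contradiction.
\end{proof}

\begin{lemma}\label{adj}
\begin{enumerate}
\item Let $H_1,\dots,H_d$ be smooth divisors on a smooth $X$, crossing
normally at $x$. Suppose that the restriction of $\fa$ to $\bigcap H_i$
is $(c,m)$-good at $x$. Then, for $0\le e\le d$, the pair
$(X,H_1+\dots+H_e+\fa^c)$ is lc at $x$ and has $r_x\le m+e$.
\item Let $\fa(b)$ be ideals on $\A^k$ with generators polynomial in
$(x,b)$. The set of $(x,b)$ such that $\fa(b)$ is not $(c,m)$-good at $x$
is Zariski closed.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pass to a general divisor. In the situation of (c), the strict
transform of $H$ on a dlt modification of $(X,H+B)$ contains a minimal
stratum by (b). By adjunction, it is itself a dlt crepant model of
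$(H,B|_H)$. Hence $r_x(X,H+B)=r_x(H,B|_H)+1$. Iteration gives the case
$e=d$. Removing $H_e$ keeps only the lc places with $v(H_e)=0$. This
lowers $r_x$ by Lemma~\ref{level}, applied to the reciprocal of an
equation of $H_e$.

(ii) The set is constructible, by generic simultaneous resolution and
Noetherian induction. If it were not closed, there would be a smooth
curve $T$ in the space of $(x,b)$ (up to normalization) with one good
point and all nearby points bad. By (i), the induced ideal on
$\A^k\times T$ is good near that point. So are its general fibers, by
generic smoothness. This is a contradiction.
\end{proof}

The following proposition is the key step. Under a crude lower bound for
log discrepancies, adding a high power of $w$ to an ideal cannot hide a
bad valuation with $v(w)>0$. The power needed does not depend on the
variety.

\begin{proposition}\label{key}
Let $X$ be smooth with $\dim X\le n+1$, let $\xi\in X$ be a closed point,
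and let $\Sigma$ be a reduced simple normal crossing divisor. Let
$\Gamma$ be a $\Q$-divisor supported in $\Sigma$, and let $w,s$ be
regular functions with divisors supported in $\Sigma$. Let $\fa\ne0$ be
an ideal and $C_0>0$ an integer with
\begin{equation}\label{crude}
A_{X,\Sigma}(v)+C_0v(w)\ge(c-\eta/2)\,v(\fa)
\qquad\text{for all $v$ through $\xi$}.
\end{equation}
Let $N>2qC_0/\eta$ and $\fb=\fa+(w^N)$. Suppose that $(X,\Gamma+\fb^c)$ is
lc at $\xi$ with $r_\xi\le r$. Then every $v$ through $\xi$ with $v(w)>0$
satisfies the following.
\begin{enumerate}
\item $A_{X,\Gamma}(v)\ge c\,v(\fa)$.
\item If equality holds, then $v$ has rank at most $r$.
\item If equality holds and $v(s)=v(\fa)\ge Nv(w)$, then $v$ has rank at
most $r-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose general divisors $D=\frac1q\sum\dv f_l$ of $\fa$ and
$D'=\frac1q\sum\dv(f_l+\mu_lw^N)$ of $\fb$, with $v(D)=v(\fa)$. After
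shrinking $X$, the hypotheses hold everywhere with $D,D'$ in place of
$\fa,\fb$. Let $D^h$ be the part of $D$ not supported in $\Sigma$. By
\eqref{crude}, $\Sigma+(c-\eta)D^h$ has coefficients at most one. Let
$\pi:Y\to X$ be its dlt modification, and put $\tilde D=\pi_*^{-1}D^h$.
Let the $E_i$ be the exceptional divisors and the strict transforms of
the components of $\Sigma$. By (d), the pair $(Y,B_Y)$ with
$B_Y=\sum E_i+c\tilde D$ is lc.

Each $E_i$ satisfies $A_{X,\Sigma}(E_i)\le(c-\eta)\ord_{E_i}D$.
Comparison with \eqref{crude} gives
\begin{equation}\label{low}
\ord_{E_i}D\le(2C_0/\eta)\ord_{E_i}w .
\end{equation}
If $\ord_{E_i}w=0$, then $\ord_{E_i}D=0$. Otherwise
$\ord_{E_i}f_l<N\ord_{E_i}w$ for all $l$, and so
$\ord_{E_i}D=\ord_{E_i}D'$. In both cases
$a_i:=A_{X,\Gamma+cD}(E_i)\ge0$. Now (i) follows from the identity
\begin{equation}\label{split}
A_{X,\Gamma+cD}(v')=A_{Y,B_Y}(v')+\sum a_i\,v'(E_i),
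\end{equation}
which holds for every valuation $v'$.

Suppose that equality holds in (i). Then $v$ is an lc place of
$(Y,B_Y)$, and $a_i=0$ whenever $E_i$ contains the center of $v$. Let $y$
be a general closed point of that center. Every lc place $v'$ of
$(Y,B_Y)$ through $y$ has a center containing that of $v$. It therefore
passes through $\xi$, and $A_{X,\Gamma+cD}(v')=0$ by \eqref{split}.
Since $v(w)>0$, some $E_i\ni y$ has $\ord_{E_i}w>0$. By
Lemma~\ref{pure}, we can choose $v'$ of rank $r_y(Y,B_Y)$ so close to
$\ord_{E_i}$ that $v'(f_l)<Nv'(w)$ for all $l$. Then $v'(D')=v'(D)$, so
$v'$ is an lc place of $(X,\Gamma+cD')$. Hence $r_y(Y,B_Y)\le r$, which
proves (ii).

In case (iii) we have $v(\tilde D)>0$, for otherwise \eqref{low} would
give $v(D)<Nv(w)$. The function $\phi=f_1\cdots f_q/s^q$ has $v(\phi)=0$,
and its divisor on $Y$ is $q\tilde D+\sum(\ord_{E_i}\phi)E_i$. So
$\ord_{E_i}\phi<0$ for some $E_i\ni y$. By Lemma~\ref{level}, the rank of
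$v$ is less than $r_y(Y,B_Y)\le r$.
\end{proof}

\begin{lemma}\label{point}
Let $N_0>2qn/\eta$ be an integer and $1\le k\le n$. Let $\fa$ be an ideal
on $\A^k$ that is $(c,m)$-good on a punctured neighborhood of $z$. If
$\fa+\fm_z^{N_0}$ is $(c,m)$-good at $z$, then so is $\fa$.
\end{lemma}

\begin{proof}
The thresholds of $\fa$ and $\fa+\fm_z^{N_0}$ at $z$ differ by at most
$k/N_0<\eta$ \cite[Theorem 2.9]{dk}. So $(\A^k,\fa^c)$ is lc at $z$ by
(d). An lc place of rank greater than $m$ through $z$ must have center
$z$. Blow up $z$, and let $\Sigma=\{w=0\}$ be the exceptional divisor.
Proposition~\ref{key}(ii), with $\Gamma=(1-k)\Sigma$ and $C_0=k$, shows
that there is no such place.
\end{proof}

\section{Preparation of smooth maps}

In Sections~6 and~7 we fix a smooth germ
\[
\bp=(g,\bh):(\R^n_x\times\R_y,0)\to(\R\times\R^l,0)
\]
such that each $\partial g/\partial x_i$ is a linear combination of the
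components of $\bh$. The variable $y$ is a parameter, and hats denote
Taylor series in $x$ at $y=0$. We assume that
$\hat\fa=(\hat g)+(\hat\bh)^2$ is $(c,m)$-good, and $(c,m')$-good at
every nonclosed point. Here $m'$ is $m$ or $m-1$; the choice $m'=m$ is
always possible. Fix an integer $K\ge c+3$.

\begin{proposition}\label{prep}
After a linear change of $x$, there are
\begin{itemize}
\item real polynomial maps $\bP_k=(G_k,\bH_k)(x_{\le k};b)$ and smooth
germs $\bb_k(x_{>k},y)$, with $b_k^0=\bb_k(0)$, for $0\le k\le n$,
\item real Nash germs $\Delta_k$ at $b_k^0$ and integers $C_k>0$, for
$0\le k<n$,
\item real polynomial maps $Q_k(x_k;b)$ and integers $N_k,M_k$, for
$1\le k\le n$,
\end{itemize}
with the following properties. Put
\begin{gather*}
W_k(x_k;b)=x_k\,\Delta_{k-1}(Q_k(x_k;b)),\qquad w_k=W_k(x_k;\bb_k),\\
\fa_k(b,u)=(G_k-u)+(\bH_k)^2\subset\C[x_{\le k}],\qquad o_k=(0,b_k^0,0).
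\end{gather*}
Let $\cZ_k$ be the set of complex $(x_{\le k},b,u)$ such that
$\fa_k(b,u)$ is not $(c,m')$-good at $x_{\le k}$.
\begin{enumerate}
\item $\bP_0(b)=b$, $\bb_0=\bp$, and
$\bP_k(x_{\le k};b)=\bP_{k-1}(x_{\le k-1};Q_k(x_k;b))$.
\item $W_k(\,\cdot\,;b_k^0)\not\equiv0$, and $\bb_{k-1}-Q_k(x_k;\bb_k)$ is
$w_k^{M_k}$ times a smooth map.
\item For $k<n$, $\Delta_k$ vanishes on $\cZ_k$ near $o_k$. Near $o_n$,
the ideal $\fa_n(b,u)$ is $(c,m)$-good, and $\cZ_n\cap\{b=b_n^0\}$
contains no point other than $o_n$.
\item For $k<n$, some polydisc $\mathbb D\subset\C^k$ about $0$, and all
complex $(b,u)$ near $(b_k^0,0)$,
\[
\int_{\mathbb D}|\fa_k(b,u)|^{-(2c-\eta)}\le C|\Delta_k(b)|^{-2C_k}.
\]
\item $N_k>\max\{2,\,2qC_{k-1}/\eta\}$ and $M_k\ge\max\{N_0,\,2KN_k\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sets $\cZ_k$ are closed by Lemma~\ref{adj}(ii), and $G_k-u$ and
$\bH_k$ vanish on them. Once (i) holds, Lemma~\ref{adj}(i) gives
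\begin{equation}\label{nest}
(x_{\le k},b,u)\in\cZ_k\ \Longrightarrow\
(x_{\le k-1},Q_k(x_k;b),u)\in\cZ_{k-1}.
\end{equation}
We argue by induction on $k$, and include the assertion
\begin{center}
$(*)_k$\quad near $o_k$, the set $\cZ_k\cap\{b=b_k^0\}$ is contained in
$\{o_k\}$.
\end{center}
It is clear for $k=0$. Suppose that $\bP_k$ and $\bb_k$ have been
constructed and that $(*)_k$ holds.

\smallskip
\underline{\it Step 1.} ({\it Choice of $\Delta_k$ for $k<n$.})
By $(*)_k$, the germ of $\cZ_k$ at $o_k$ is finite over the $b$-space.
Its image is a union of analytic branches of an algebraic set and is
invariant under conjugation. So it is defined by real Nash functions. We
claim that one of them, which we call $\Delta_k$, satisfies
$\Delta_k(\hat\bb_k)\ne0$. For $k=0$ this holds because $\hat\bh\ne0$.

Let $k\ge1$ and suppose that the claim is false. By finiteness there is a
prime $\fp\subset\C[[x]]$ such that $\C[[x]]/\fp$ is a finite extension
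of $\C[[x_{>k}]]$, and such that $(x_{\le k},\hat\bb_k,u)$ lies in
$\cZ_k$ modulo $\fp$, where $u=G_k(x_{\le k};\hat\bb_k)\bmod\fp$. Let $F$
be an algebraic closure of the residue field of $\fp$. It is abstractly
isomorphic to $\C$. Let $z\in F^k$ be the image of $x_{\le k}$. Since
quasi-finiteness is an open condition, $z$ is an isolated point of the
set where $\fa_k(\hat\bb_k,u)\subset F[x_{\le k}]$ is not $(c,m')$-good.

By \eqref{nest} and (iii), $\hat w_k\in\fp$. By (ii),
$\hat\bb_{k-1}\equiv Q_k(x_k;\hat\bb_k)$ modulo $\fp^{N_0}$. Applying
\eqref{nest} again gives $\hat w_{k-1}\in\fp$, and so on. Hence
\begin{equation}\label{cong}
\hat\bp\equiv\bP_k(x_{\le k};\hat\bb_k)\pmod{\fp^{N_0}} .
\end{equation}
In particular $\hat\bh\equiv0$ modulo $\fp$. Thus $\fp$ contains the
partial derivatives of $\hat g$. A power series without constant term
lies in the radical of its Jacobian ideal, so $\hat g\in\fp$ and $u=0$.

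Taylor expansion in $x_{\le k}$ at $z$ defines a local homomorphism
$\C[[x]]_\fp\to F[[x_{\le k}-z]]$. Both rings are regular of dimension
$k$. By separability $\fp$ generates the maximal ideal, so the
homomorphism is regular. As $\fp$ is not maximal, the image of $\hat\fa$
is $(c,m')$-good. By \eqref{cong}, so is
$\fa_k(\hat\bb_k,0)+\fm_z^{N_0}$. Lemma~\ref{point} now shows that
$\fa_k(\hat\bb_k,0)$ is $(c,m')$-good at $z$, a contradiction.

\smallskip
\underline{\it Step 2.} ({\it The case $k=n$.})
If $o_n\notin\cZ_n$, there is nothing to prove. Otherwise \eqref{cong}
holds with $\fp$ the maximal ideal. Then $(*)_n$ and Lemma~\ref{point}
show that $\fa_n(b_n^0,0)$ is $(c,m)$-good at the origin. By
Lemma~\ref{adj}(ii) this persists near $o_n$.

\smallskip
\underline{\it Step 3.} ({\it Proof of} (iv).)
Take a closed polydisc $\mathbb D$ and a compact neighborhood of
$(b_k^0,0)$ on whose product (iii) holds. Choose a rational $c''$ with
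$c-\eta/2<c''<c$. By Demailly and Koll\'ar \cite[Theorem 0.2]{dk},
$\int_{\mathbb D}|\fa_k(b,u)|^{-2c''}$ is locally bounded where
$\Delta_k(b)\ne0$. Let $M(b,u,\e)$ be the function of Lemma~\ref{weak}
for the sets $\{|\fa_k(b,u)|\le\e\}\subset\mathbb D$. Then
$\sup_\e\e^{-2c''}M$ is semialgebraic and locally bounded where
$\Delta_k\ne0$. By \L ojasiewicz's inequality it is
$O(|\Delta_k|^{-2C_k})$ for some $C_k$. The upper bound in
Lemma~\ref{weak}, with $\sigma$ small, gives (iv).

\smallskip
\underline{\it Step 4.} ({\it Division.})
Choose $N_{k+1}$ and $M_{k+1}$ as in (v). After a linear change of
$x_{>k}$, the germ $w=x_{k+1}\Delta_k(\bb_k)$ vanishes to finite order on
the $x_{k+1}$-axis. By Malgrange's division theorem \cite{mal}, $\bb_k$
is a polynomial in $x_{k+1}$ plus a smooth multiple of $w^{M_{k+1}}$. The
coefficients of this polynomial form a smooth map
$\bb_{k+1}(x_{>k+1},y)$, and we write the polynomial as
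$Q_{k+1}(x_{k+1};\bb_{k+1})$. Define $\bP_{k+1}$ by (i). Since
$M_{k+1}\ge2$, $w_{k+1}$ is a unit times $w$, which gives (ii). On
$\cZ_{k+1}\cap\{b=b_{k+1}^0\}$ we have $W_{k+1}=0$ by \eqref{nest}, and
hence $x_{k+1}=0$. Now $(*)_{k+1}$ follows from \eqref{nest} and $(*)_k$.
\end{proof}

\section{Volumes of semialgebraic selections}

Fix $0\le k\le n$ and constants $C_*,\varrho>0$. For $k\le j\le n$ let
$\beta_j=(b_j,u_j)$ be real variables; the $\beta_j$ with $j<k$ play no
role. Write $W_j=W_j(x_j;b_j)$ and
\[
\tau_j=\sum_{k<i\le j}|W_i|^{N_i}.
\]
Let $\cS_k$ be the set of $(\e,x,\beta)$ satisfying
\begin{gather}
|x|,\ |b_j-b_j^0|,\ |u_j|\le\varrho\qquad(k\le j\le n),\label{s1}\\
|G_k(x_{\le k};b_k)-u_k|+|\bH_k(x_{\le k};b_k)|^2\le C_*\e,\label{s2}\\
\begin{split}
|b_j-Q_{j+1}(x_{j+1};b_{j+1})|&\le C_*|W_{j+1}|^{N_{j+1}},\\
|u_j-u_{j+1}|&\le C_*\tau_{j+1}\qquad(k\le j<n).
\end{split}\label{s3}
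\end{gather}

\begin{proposition}\label{vol}
Given $C_*$, let $\varrho$ be sufficiently small. Then $\cS_k$ has type
$(c,m)$, and $\cS_k\cap\{b_n=b_n^0,\ |x|\ge\rho\}$ has type $(c,m')$ for
every $\rho>0$.
\end{proposition}

\begin{proof}
Let $\mu=m$ in the first case and $\mu=m'$ in the second. Fix a
semialgebraic selection, and let $E=\{(\e,x):x\in E_\e\}$.

\smallskip
\underline{\it Step 1.} ({\it Algebraic models.})
Put $\omega_j=\Delta_j(b_j)$ for $k\le j<n$, and $\omega_n=1$. By
\eqref{s3} and the smallness of $\varrho$, we have
$|W_{j+1}|\le2|\omega_j|$ on $E$. By Proposition~\ref{prep}(ii),
$W_{j+1}\ne0$ almost everywhere. Let $\theta_j(\e,x_{>j})$ be the infimum
of $\tau_j$ on the fiber of $E$ over $(\e,x_{>j})$. In particular
$\theta_k=0$. With $N=N_{j+1}$, the quotients
\begin{equation}\label{quot}
\frac{b_j-Q_{j+1}(x_{j+1};b_{j+1})}{\omega_j^N},\qquad
\frac{u_j-u_{j+1}}{\theta_j+|\omega_j|^N},\qquad
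\frac{\theta_{j+1}}{\theta_j+|\omega_j|^N}
\end{equation}
depend only on $(\e,x_{>j})$. They are bounded, by \eqref{s3} and the
definition of $\theta_j$.

Up to a null set, $E$ is a finite union of connected open semialgebraic
sets on which all these functions are Nash and no $\omega_j$ vanishes. We
may assume that $E$ is one of them. Let $L_j$ be the field generated over
$\R$ by $\e$, $x_{>j}$ and the $b_i,u_i,\theta_i,\omega_i$ with $i\ge j$.
It is finite over $\R(\e,x_{>j})$. For $j=n,n-1,\dots,k$ choose a smooth
projective model $T_j$ of $L_j$, mapping to $T_{j+1}$, on which these
generators and the quotients \eqref{quot} are morphisms to $\mathbb P^1$.
We also arrange that the divisors of $\e$, of $\omega_j$ and of the form
$dx_{>j}\wedge d\e/\e$ lie in a simple normal crossing divisor
$\Sigma_j$.

Put $X_j=\A^j\times T_j$, and pull $\Sigma_j$ back to $X_j$. Let
$\Gamma_j=-\dv(dx\wedge d\e/\e)$ and $A(v)=A_{X_j,\Gamma_j}(v)$. Outside
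a null set, $E$ lifts to a relatively compact subset of $X_k(\R)$. Let
$\xi_k$ be a point of its closure, and let $\xi_j\in X_j$ be the images.
The bounded functions above are regular at $\xi_j$. Near $\xi_j$ consider
the ideal
\[
\mathfrak c_j=\fa_j(b_j,u_j)+(\theta_j).
\]
The regularity of \eqref{quot} and Proposition~\ref{prep}(i) give
\begin{equation}\label{incl}
\mathfrak c_{j+1}\mathcal O_{X_j}\subset\mathfrak c_j+(\omega_j^{N_{j+1}}).
\end{equation}

\smallskip
\underline{\it Step 2.} ({\it Log discrepancies.})
We work over $\C$ and prove, by descending induction on $j$:
\begin{itemize}
\item[$({\rm G}_j)$] Every $v$ through $\xi_j$ satisfies
$A(v)\ge c\,v(\mathfrak c_j)$. If equality holds, then $v$ has rank at
most $\mu+1$. If in addition $v(\mathfrak c_j)=v(\e)>0$, then $v$ has
rank at most $\mu$.
\end{itemize}

Suppose first that $v(\omega_j)=0$, which is always so for $j=n$. Take a
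general closed point $\xi'$ of the center of $v$, close to $\xi_j$. By
Proposition~\ref{prep}(iii), the restriction of $\mathfrak c_j$ to the
fiber of $X_j\to T_j$ through $\xi'$ is $(c,\mu)$-good at $\xi'$. By
Lemma~\ref{adj}(i), $(X_j,\Sigma_j+\mathfrak c_j^c)$ is lc at $\xi'$ with
$r_{\xi'}\le\mu+e$, where $e$ is the number of components of $\Sigma_j$
through $\xi'$.

The pair $(\A^{n-j}\times\A^1,\{\e=0\})$ is lc, and its only lc places
are the multiples of $\ord_{\{\e=0\}}$. Hence $\Gamma_j\le\Sigma_j$ near
$\xi'$, and two components with coefficient one in $\Gamma_j$ cannot meet
there. This gives $A(v)\ge c\,v(\mathfrak c_j)$. In case of equality, all
components of $\Sigma_j$ through $\xi'$ have coefficient one. So $e\le1$,
and the rank is at most $\mu+1$. If also $v(\mathfrak c_j)=v(\e)>0$, then
$e=1$. Along that component $\e$ vanishes and $\mathfrak c_j$ does not.
Apply Lemma~\ref{level} to $f_1\cdots f_q/\e^q$, where the $f_l$ define a
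general divisor of $\mathfrak c_j$. It shows that the rank is at most
$\mu$.

Now suppose that $v(\omega_j)>0$, so that $j<n$. Restriction of
valuations under the generically finite map $X_j\to X_{j+1}$ preserves
$A$ and the rank. By \eqref{incl} and $({\rm G}_{j+1})$, the three
assertions hold for the ideal
$\fb=\mathfrak c_j+(\omega_j^{N_{j+1}})$. Let $\sigma$ be a local
equation of $\Sigma_j$. By Proposition~\ref{prep}(iv) and Fubini's
theorem,
\[
|\omega_j|^{2C_j}\,|\mathfrak c_j|^{-(2c-\eta)}\,|\sigma|^{2\delta-2}
\]
is integrable near $\xi_j$ for every $\delta>0$. This implies
\eqref{crude} with $C_0=C_j$ and $w=\omega_j$. So Proposition~\ref{key}
applies with $r=\mu+1$ and $s=\e$. It gives the first two assertions, and
the third when $v(\mathfrak c_j)\ge N_{j+1}v(\omega_j)$. In the remaining
case $v(\mathfrak c_j)=v(\fb)$, and the third assertion is that for
$\fb$.

\smallskip
\underline{\it Step 3.} ({\it Integration.})
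Take a log resolution over $\R$ of $\Sigma_k$, $\mathfrak c_k$ and
$\mathfrak c_k+(\e)$. The lift of $E$ has compact closure. Near a point
of that closure there are real coordinates $z$ in which, up to units,
\[
\e=\prod z_i^{e_i},\qquad \mathfrak c_k=\Bigl(\prod z_i^{l_i}\Bigr),\qquad
dx\wedge\frac{d\e}\e=\prod z_i^{a_i-1}\,dz .
\]
By \eqref{s2}, $l_i\ge e_i$. By $({\rm G}_k)$, $a_i\ge c\,l_i\ge c\,e_i$.
Also $a_i>0$ whenever $e_i=0$. Let $J=\{i:a_i=c\,e_i\}$. If $J$ is
nonempty, a monomial valuation with independent weights on the $z_i$,
$i\in J$, satisfies $A(v)=c\,v(\mathfrak c_k)$ and
$v(\mathfrak c_k)=v(\e)>0$. So $\#J\le\mu$ by $({\rm G}_k)$. The integral
of $\prod|z_i|^{a_i-1}dz$ over $s\le|\e|\le2s$ is
$O(s^c|\log s|^{\#J-1})$. Summing over finitely many charts gives
\eqref{type}.
\end{proof}

\section{Proofs of the theorems in Section~3}

\subsection{Integrals over the nearly critical set}

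\begin{proposition}\label{near}
Let $\bp=(g,\bh)$ be as in Section~6. There are a neighborhood $V$ of the
origin and $\e_0>0$ with the following property. Let $a(x,y)$ be smooth,
and let $\chi$ be a Lipschitz semialgebraic function supported in the
unit ball of $\R^l$. For $|y|\le\e_0$, $0<\e\le\e_0$ and
$\e^{-1}\le t\le\e^{-2}$ put
\[
J(\Omega)=\int_\Omega e^{itg}\,a\,\chi(\bh/\sqrt\e)\,dx .
\]
\begin{enumerate}
\item $|J(V)|\le C\e^c|\log\e|^{m-1}$.
\item If $m'=m-1$ and $y=0$, then
$|J(V\cap\{|x|\ge\rho\})|\le C\tau\,\e^c|\log\e|^{m-1}$ for all small
$\tau>0$, all $\e\le\e(\tau)$ and all $\rho\ge\e^\tau$.
\end{enumerate}
The constant $C$ does not depend on $y,\e,t,\tau,\rho$.
\end{proposition}

\begin{proof}
Let $V$ be a small cube in the coordinates of Proposition~\ref{prep}. The
constants that enter $C_*$ below are computed on a fixed cube, and $V$
and $\e_0$ are shrunk afterwards. We write $\bP_j$ for
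$\bP_j(x_{\le j};\bb_j)$. By Proposition~\ref{prep}(i) and (ii),
\begin{equation}\label{err}
|\bp-\bP_j|\le C\sum_{i\le j}|w_i|^{M_i},\qquad
|\nabla_{x_{\le j}}(g-G_j)|\le C\sum_{i\le j}|w_i|^{M_i-1}.
\end{equation}
Each $w_i$ is a unit times a monic polynomial in $x_i$ \cite{mal}. Divide
$a$ by $w_1^{M_1}$, the coefficients of the remainder by $w_2^{M_2}$, and
so on. By Mather's global division theorem \cite{mat}, this can be done
on a cube independent of $a$. We obtain polynomials $a_j$ in $x_{\le j}$,
of bounded degree and with bounded coefficients depending on
$(x_{>j},y)$, such that $|a-a_j|\le C\sum_{i\le j}|w_i|^{M_i}$.

Define Lipschitz semialgebraic functions by $e_0=0$ and
\[
e_j(x_{\le j};b)=e_{j-1}(x_{\le j-1};Q_j(x_j;b))+|W_j(x_j;b)|^{M_j},
\]
and evaluate them at $b=\bb_j$. Then $|w_j|^{M_j}\le e_j$ and
$|e_j-e_{j-1}|\le C'|w_j|^{M_j}$ for some $C'$. Put
\[
S_j=\{x\in V:e_j\le jC'\e^K\},\qquad
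V_k=S_k\setminus\bigcup_{j>k}S_j .
\]
The sets $V_0,\dots,V_n$ partition $V$. For fixed $x_{>k}$, the slice of
$V_k$ belongs to a fixed semialgebraic family. On $V_k$ we have
\begin{equation}\label{stop}
\sum_{i\le k}|w_i|^{M_i}\le C\e^K,\qquad\text{and}\qquad
|w_{k+1}|^{M_{k+1}}>\e^K\ \text{ if }k<n .
\end{equation}
The second inequality holds because otherwise $x\in S_{k+1}$.

In $J(V_k)$ replace $\bp$ by $\bP_k$ and $a$ by $a_k$. The error is
$O(\e^{K-2})=o(\e^c)$. Now apply Lemma~\ref{stat} in the variables
$x_{\le k}$, and integrate in $x_{>k}$. We get
$|J(V_k)|\le C\vol E+o(\e^c)$, where
\[
E=\{x\in V_k:\ |\bH_k|\le\sqrt\e,\ |G_k-u_k|\le4\e\}
\]
for some Borel function $u_k(x_{>k})$, which may be taken with rational
values.

On $E$ we have $|\nabla g|\le C|\bh|\le C\sqrt\e$ and $|g-u_k|\le C\e$.
Let $j>k$, and define $\tau_j$ as in Section~7 with $b_i=\bb_i$. By
\eqref{stop} and Proposition~\ref{prep}(v),
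$\sqrt\e\le|w_{k+1}|^{N_{k+1}}\le\tau_j$. Hence \eqref{err} gives
\[
|g-G_j|+|\nabla_{x_{\le j}}G_j|\le C\tau_j\qquad\text{on }E .
\]
By Lemma~\ref{sard}, at each point of $E$ we have $|g-u_j|\le C\tau_j$
for one of boundedly many Borel functions $u_j(x_{>j})$. Therefore $E$ is
covered by boundedly many sets on each of which the functions
$(\bb_j,u_j)$ satisfy \eqref{s1}--\eqref{s3}. Each of these sets is
contained in the set $E_\e$ of a selection for $\cS_k$.
Propositions~\ref{vol} and~\ref{select}(i) now give (i).

For (ii), intersect all the sets with $\{|x|\ge\rho\}$. Since $y=0$, we
have $\bb_n=b_n^0$. So Proposition~\ref{select}(ii) applies to
$\cS_k\cap\{b_n=b_n^0\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{osc}}
First let $g(x,y)$ and $\varphi(x,y)$ be smooth, with $g(x,0)=f(x)$.
Apply Proposition~\ref{near} with $\bh=\nabla_xg$, so that
$\hat\fa=\fa_f$. Consider those $|y|\le\e_0$ for which
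$\varphi(\cdot,y)$ is supported in the interior of $V$.

Fix an integer $L>2c$. Let $\chi_0$ be a semialgebraic $C^{L+1}$ function
supported in the unit ball and equal to one near the origin. Put
$\chi_1(\xi)=\chi_0(\xi)-\chi_0(2\xi)$, and insert in $I_g$ the partition
\begin{equation}\label{dyad}
1=\chi_0(\sqrt t\,\nabla g)
+\sum_{\lambda=2,4,8,\dots}\chi_1(\sqrt t\,\nabla g/\lambda).
\end{equation}
In the term with index $\lambda$ put $\e=\lambda^2/t$, and integrate by
parts $L$ times with the operator
$(it|\nabla g|^2)^{-1}\nabla g\cdot\nabla$. Each step gains
$(t\e)^{-1}=\lambda^{-2}$. The result is $\lambda^{-2L}$ times a finite
sum, with bounded coefficients, of integrals
\begin{equation}\label{terms}
\int_Ve^{itg}a_\nu\,\psi_\nu(\nabla g/\sqrt\e)\,dx .
\end{equation}
Here the $a_\nu$ are polynomials in derivatives of $g$ and $\varphi$, and
the $\psi_\nu$ are Lipschitz semialgebraic functions supported in the
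unit ball. Neither depends on $t$ or $\lambda$. The first term of
\eqref{dyad} already has this form, with $\lambda=1$.

Let $t$ be large. For $\lambda\le t^{1/4}$, Proposition~\ref{near}(i)
bounds \eqref{terms} by $C\lambda^{2c}t^{-c}(\log t)^{m-1}$. The terms
with $\lambda>t^{1/4}$ contribute $O(t^{-L/2})$ by the trivial estimate.
Summing, we obtain
\begin{equation}\label{family}
|I_{g(\cdot,y)}(t;\varphi(\cdot,y))|\le Ct^{-c}(\log t)^{m-1}\qquad(t\ge2),
\end{equation}
uniformly in these $y$.

Now suppose that the theorem is false. Then for every $j$ there are
$g_j$, $\varphi_j$ and $t_j\ge2$ such that $\|g_j-f\|_{C^j(U)}\le2^{-j}$,
$\|\varphi_j\|_{C^j}=2^{-j}$, $\varphi_j$ is supported in $\{|x|<1/j\}$,
and
\[
|I_{g_j}(t_j;\varphi_j)|>j\,t_j^{-c}(\log t_j)^{m-1}.
\]
Choose $\psi\in C_0^\infty((-1/8,1/8))$ with $\psi(0)=1$, and put
$\psi_j(y)=\psi(j^2(y-1/j))$. The functions
\[
g(x,y)=f(x)+\sum_j\psi_j(y)(g_j-f)(x),\qquad
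\varphi(x,y)=\sum_j\psi_j(y)\varphi_j(x)
\]
are smooth, and they equal $g_j$ and $\varphi_j$ at $y=1/j$. This
contradicts \eqref{family}. \qed

\subsection{Proof of Theorem~\ref{sub}}
Let $G(x,y)$ be smooth with $G(x,0)=F(x)$. Apply
Proposition~\ref{near}(i) with $g=0$, $\bh=G$, $a=1$, and with a function
$\chi\ge0$ equal to one on the ball of radius $1/2$. The ideal
$\hat\fa=(\hat F)^2$ is $(c/2,m)$-good. This gives the volume bound
uniformly for small $y$. The last paragraph of the previous proof then
gives uniformity on a $C^N$ ball. The statement on the zeta function
follows by integrating the volume bound in $\e$. \qed

\subsection{Proof of Theorem~\ref{flat}}
Decompose $I_f$ and $I_{f^\circ}$ as in \eqref{dyad} and \eqref{terms}.
The terms with $\lambda>t^{1/4}$ are $o(t^{-c})$. Fix a small $\tau>0$.
On $\{|x|<t^{-\tau}\}$, corresponding integrands in \eqref{terms} differ
by $O(t^{-p})$ for every $p$, because $f-f^\circ$ is flat. Since
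$t^{-\tau}\ge\e^{2\tau}$, Proposition~\ref{near}(ii) applies on the
complement, to $f$ and to $f^\circ$ separately. Summing over $\lambda$,
\[
\limsup_{t\to\infty}\,t^c(\log t)^{1-m}
|I_f(t;\varphi)-I_{f^\circ}(t;\varphi)|\le C\tau ,
\]
with $C$ independent of $\tau$. Let $\tau\to0$. \qed

\subsection{Proof of Theorem~\ref{varch}}
Part (i) follows from Lemma~\ref{newton} and Theorems~\ref{osc}
and~\ref{sub}. For (ii), write $\hat f=\sum x^p\hat\psi_p$ as a finite
sum with $p\in\Gamma_+(f)$. Realize each $\hat\psi_p$ by a real smooth
function $\psi_p$, using Borel's theorem. Then $f^\circ=\sum x^p\psi_p$
belongs to $\hat{\mathcal E}(U)$ \cite[Proposition 6.3]{kn}, and
$f-f^\circ$ is flat. By Lemma~\ref{newton}, Theorem~\ref{flat} applies.
Theorem~\ref{known} for $f^\circ$ gives the limit. \qed

\section{Examples}

\subsection{Example 1}
Let $f=x_1^2x_2^2x_3^2+h(x)$, where $h$ is any real flat function. In
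general $f\notin\hat{\mathcal E}(U)$, and its zero set can be very
irregular. The principal face is the vertex $(2,2,2)$. For the monomial,
the zeta function has leading part $\varphi(0)(s+1/2)^{-3}$ at $s=-1/2$.
Theorem~\ref{varch}(ii) therefore gives, independently of $h$,
\[
\lim_{t\to\infty}t^{1/2}(\log t)^{-2}I_f(t;\varphi)
=\frac{\sqrt\pi}2\,e^{i\pi/4}\,\varphi(0).
\]

\subsection{Example 2}
The following is a flat variant of the unstable example in \cite{var}:
\[
f=\bigl(x_1^2+x_2^2+x_3^2-e^{-1/x_4^2}\bigr)^2 .
\]
It has $d(f)=4/3$, and is nondegenerate over $\R$ but not over $\C$. The
ideal $\fa_f$ is $(1/2,1)$-good. Use $r=x_1^2+x_2^2+x_3^2$ as a variable.
Stationary phase in $r$ and dominated convergence in $x_4$ show that
$t^{1/2}I_f(t;\varphi)$ has a nonzero limit when $\varphi\ge0$ and
$\varphi(0)>0$. Thus Theorem~\ref{osc} is sharp for $f$, while the bound
$t^{-1/d(f)}=t^{-3/4}$ is false. The complex invariant is attained here
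through a flat term, although $\hat f$ itself decays faster.

\subsection{Example 3}
For $f=x_1^2+e^{-1/|x_2|^\alpha}$, $\alpha>0$, the principal face is not
compact. Iosevich and Sawyer \cite{is} showed that
$t^{1/2}I_f(t;\varphi)\to0$, while the limit for the phase $x_1^2$ is in
general nonzero. So the hypothesis at nonclosed points in
Theorem~\ref{flat}, and the compactness in Theorem~\ref{varch}(ii),
cannot be dropped.

\begin{thebibliography}{99}

\bibitem{agv} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko,
{\it Singularities of Differentiable Maps II}, Birkh\"auser, 1988.

\bibitem{bgzz} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich,
A stationary set method for estimating oscillatory integrals,
arXiv:2103.08844.

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy,
{\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{ckm} R. Cluckers, J. Koll\'ar and M. Musta\c{t}\u{a},
The log canonical threshold and rational singularities, arXiv:2202.08425.

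\bibitem{clr} G. Comte, J.-M. Lion and J.-P. Rolin,
Nature log-analytique du volume des sous-analytiques,
Illinois J. Math. {\bf 44} (2000).

\bibitem{dak} D. D'Acunto and K. Kurdyka,
Explicit bounds for the \L ojasiewicz exponent in the gradient inequality
for polynomials, Ann. Polon. Math. {\bf 87} (2005).

\bibitem{dfem} T. de Fernex, L. Ein and M. Musta\c{t}\u{a},
Shokurov's ACC conjecture for log canonical thresholds on smooth
varieties, Duke Math. J. {\bf 152} (2010).

\bibitem{dk} J.-P. Demailly and J. Koll\'ar,
Semi-continuity of complex singularity exponents and K\"ahler--Einstein
metrics on Fano orbifolds, Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001).

\bibitem{dui} J. J. Duistermaat,
Oscillatory integrals, Lagrange immersions and unfolding of
singularities, Comm. Pure Appl. Math. {\bf 27} (1974).

\bibitem{fuj} O. Fujino,
Fundamental theorems for the log minimal model program,
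Publ. RIMS {\bf 47} (2011).

\bibitem{gre} M. Greenblatt,
The asymptotic behavior of degenerate oscillatory integrals in two
dimensions, J. Funct. Anal. {\bf 257} (2009).

\bibitem{gre2} M. Greenblatt,
Stability of oscillatory integral asymptotics in two dimensions,
arXiv:1112.4206.

\bibitem{hmx} C. D. Hacon, J. McKernan and C. Xu,
ACC for log canonical thresholds, Ann. of Math. {\bf 180} (2014).

\bibitem{im} I. A. Ikromov and D. M\"uller,
Uniform estimates for the Fourier transform of surface carried measures
in $\R^3$ and an application to Fourier restriction,
J. Fourier Anal. Appl. {\bf 17} (2011).

\bibitem{is} A. Iosevich and E. Sawyer,
Maximal averages over surfaces, Adv. Math. {\bf 132} (1997).

\bibitem{jm} M. Jonsson and M. Musta\c{t}\u{a},
Valuations and asymptotic invariants for sequences of ideals,
Ann. Inst. Fourier {\bf 62} (2012).

\bibitem{kam} J. Kamimoto,
Resolution of singularities for $C^\infty$ functions and meromorphy of
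local zeta functions, J. Funct. Anal. {\bf 286} (2024).

\bibitem{kn} J. Kamimoto and T. Nose,
Toric resolution of singularities in a certain class of $C^\infty$
functions and asymptotic analysis of oscillatory integrals,
J. Math. Sci. Univ. Tokyo {\bf 23} (2016). Numbers refer to the 2012
arXiv version.

\bibitem{kar} V. N. Karpushkin,
A theorem concerning uniform estimates of oscillatory integrals when the
phase is a function of two variables, J. Soviet Math. {\bf 35} (1986).

\bibitem{kaw} M. Kawakita,
Inversion of adjunction on log canonicity, Invent. Math. {\bf 167} (2007).

\bibitem{kol} J. Koll\'ar,
{\it Singularities of the Minimal Model Program},
Cambridge University Press, 2013.

\bibitem{lr} J.-M. Lion and J.-P. Rolin,
Th\'eor\`eme de pr\'eparation pour les fonctions
logarithmico-exponentielles, Ann. Inst. Fourier {\bf 47} (1997).

\bibitem{mal} B. Malgrange,
{\it Ideals of Differentiable Functions}, Oxford University Press, 1966.

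\bibitem{mat} J. N. Mather,
Stability of $C^\infty$ mappings I. The division theorem,
Ann. of Math. {\bf 87} (1968).

\bibitem{pss} D. H. Phong, E. M. Stein and J. Sturm,
On the growth and stability of real-analytic functions,
Amer. J. Math. {\bf 121} (1999).

\bibitem{ps} D. H. Phong and J. Sturm,
Algebraic estimates, stability of local zeta functions, and uniform
estimates for distribution functions, Ann. of Math. {\bf 152} (2000).

\bibitem{var} A. N. Varchenko,
Newton polyhedra and estimation of oscillating integrals,
Funct. Anal. Appl. {\bf 10} (1976).

\end{thebibliography}
\end{document}
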